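\documentclass[12pt]{article}

\usepackage{amsfonts,amsthm,amssymb,amsmath,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Random partitions, patched kernels, and the union problem for $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study metric spaces that are covered by a few subsets, each isometric to a subset of $L^p$. For $p=2$, we show that a union of $k$ such subsets embeds into Hilbert space with distortion $O((\log k)^2)$; the best previous bound was polynomial in $k$. For every other $p\in[1,\infty)$, we show that a union of two such subsets can require arbitrarily large distortion in $L^p$. This solves the union problem for $L^1$, and the corresponding question of Makarychev and Makarychev for all $p$. When $p=1$, our $N$-point examples have distortion $\Omega(\sqrt{\log N}/\log\log N)$, which is optimal up to the denominator.
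\end{abstract}

\section{Introduction}

For $1\leq p<\infty$, the \emph{$L^p$ distortion} $c_p(X)$ of a metric space $X$ is the infimum of those $D$ for which there is a map $\Phi$ from $X$ to some $L^p$ space with
$$
d(x,y)/D\leq \|\Phi(x)-\Phi(y)\|\leq d(x,y)\qquad (x,y\in X).
$$
A natural way to bound it is to cut $X$ into pieces that are already understood, and to combine their embeddings. The \emph{union problem} asks whether this is always possible.

\begin{definition}\label{union}
A metric space is a \emph{$(p,k)$-union} if it is covered by $k$ subsets, each of which is isometric to a subset of an $L^p$ space.
\end{definition}

\noindent Distances between points in different pieces are constrained only by the triangle inequality.Dadarlat and Guentner \cite{DG} showed that finite unions preserve coarse embeddability into Hilbert space. Answering a question of Naor, Makarychev and Makarychev \cite{MM} proved the bi-Lipschitz version: every $(2,2)$-union has $c_2(X)\leq 8.93$. Two problems remained.

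The first is the growth of the largest Euclidean distortion $D_k$ of a $(2,k)$-union \cite[Question 6]{MM}. When the pieces are points, the answer has order $\log k$, by the theorems of Bourgain \cite{Bo85} and of Linial, London and Rabinovich \cite{LLR}. For general pieces, Chakarov, Mahabadi, Y.~Makarychev and Vakilian \cite{CMMV} recently obtained the first polynomial bound, $D_k=O(k^{1.128}\log k)$.

The second, also asked in \cite{MM}, is whether $(p,2)$-unions have bounded $L^p$ distortion when $p\neq 2$. The case $p=1$ has had the most attention: see \cite{MN,NR,OR}, and \cite{KK}, where it is recorded as a well-known open problem. Naor and Rabani \cite{NR} suggested twisted unions of hypercubes as possible counterexamples, but Ostrovskii and Randrianantoanina \cite{OR} showed that these embed into $L^1$.

We answer the first question up to the power of the logarithm, and the second for every $p$.

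\begin{theorem}\label{hilbert}
There is a universal constant $C$ such that for $k\geq 2$, every $(2,k)$-union $X$ satisfies
$$
c_2(X)\leq C(\log k)^2.
$$
\end{theorem}

\begin{theorem}\label{lp}
Let $1\leq p<\infty$ and $p\neq 2$. There is $c=c(p)>0$ such that for every large $N$ there is a $(p,2)$-union $X$ with at most $N$ points and
$$
c_p(X)\geq(\log N)^c.
$$
When $p=1$, one can arrange that
$$
c_1(X)\geq c\,\frac{\sqrt{\log N}}{\log\log N}.
$$
\end{theorem}

\noindent An $N$-point $(1,2)$-union always has $c_1(X)=O(\sqrt{\log N})$: see Remark \ref{sharp}.\\

Our starting point is an argument of Willett \cite[Section 3]{W}, which builds on \cite{DG} and on work of Mendel and Naor \cite{MN}. He covers a random regular graph by two pieces, each carrying a kernel that is at least locally of negative type. He then exponentiates these to get kernels $k_i$ of (locally) positive type, and patches them by the formula
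\begin{equation}\label{patch}
k(x,y)=\sum_i\phi_i(x)k_i(x,y)\phi_i(y),
\end{equation}
where $\sum_i\phi_i^2=1$ and the $\phi_i$ vary slowly. We prove Theorem \ref{hilbert} by applying this scheme to $k$ pieces and to all scales at once. Our cut-off functions come from a random ordering of the pieces, so that on average only $O(\log k)$ terms are active at each point. For a bi-Lipschitz conclusion, each kernel must first be extended off its piece with Lipschitz control. The next theorem does this.

\begin{theorem}\label{extension}
There is a universal constant $C$ with the following property. Let $X$ be a finite $(2,k)$-union with $k\geq2$, let $S\subseteq X$ be non-empty, and let $\pi:X\to S$ be a nearest point map. For every $1$-Lipschitz map $f$ from $S$ to a Hilbert space $\HH$, there is a $C(\log k)^{3/2}$-Lipschitz map $F:X\to\HH$ such that
$$
\|F(x)-f(\pi(x))\|\leq C\sqrt{\log k}\;d(x,S)\qquad(x\in X).
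$$
In particular, $F$ extends $f$.
\end{theorem}

Nearest point maps are combined with Kirszbraun's theorem already in \cite{MM}, and extension by averaging over random partitions is due to Lee and Naor \cite{LN}. The new point is that passing from one piece to the next can be made to cost only a factor $1+1/\log k$, at the price of additive errors that do not compound.

Theorem \ref{lp} shows that no such patching is possible in any other $L^p$. Its examples have the same shape as the graphs in \cite{W}: two good pieces, whose union obeys a Poincar\'e inequality. Their analysis is independent of \cite{W}, however, and we credit its ingredients in Sections \ref{smallsec} and \ref{largesec}.

\subsection*{Outline of the paper}

Section \ref{partsec} contains the estimates on random partitions. In Section \ref{eucsec} we prove Theorem \ref{extension} and carry out the patching. Sections \ref{smallsec} and \ref{largesec} build the counterexamples for $p<2$ and $p>2$ respectively. Section \ref{mainsec} deduces Theorems \ref{hilbert} and \ref{lp} and says what remains open.

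\subsection*{Notation and conventions}

Vector spaces are real and logarithms are natural. We write $A\lesssim B$ if $A\leq CB$, where $C$ is universal in Sections \ref{partsec} and \ref{eucsec} and may depend on $p$ afterwards. We write $A\asymp B$ if $A\lesssim B\lesssim A$. We use freely that Hilbert space embeds isometrically into $L^p$, together with three classical theorems.
\begin{itemize}
\item (Kirszbraun \cite{Ki}.) An $L$-Lipschitz map from a subset of a Hilbert space to a Hilbert space has an $L$-Lipschitz extension to the whole space.
\item (Schoenberg \cite{Sch}.) For $s>0$, the kernel $\exp(-s\|g-g'\|^2)$ on a Hilbert space has positive type.
\item (Rosenthal \cite{Ro}.) If $p\geq 2$ and $Y_j$ are independent symmetric random variables, then $\E|\sum Y_j|^p\lesssim\sum\E|Y_j|^p+(\sum\E Y_j^2)^{p/2}$.
\end{itemize}

\section{Some random partitions}\label{partsec}

The partitions in this section are those of Calinescu, Karloff and Rabani \cite{CKR}, with subsets as centres instead of points. The estimate we need, Lemma \ref{frt}, is a weighted form of one due to Fakcharoenphol, Rao and Talwar \cite{FRT}.

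Fix a finite metric space $X$ with at least two points, a cover of $X$ by non-empty sets $U_1,\dots,U_k$ with $k\geq 2$, and one more non-empty subset $U_0$. Set
$$
r_i(x):=d(x,U_i),\qquad m:=1+\log k,\qquad \Lambda:=(1+1/m)^{1/2}.
$$
Let $\prec$ be a uniformly random total order on $\{1,\dots,k\}$, extended by putting $0$ first. Let $\beta$ be uniform on $[1,2)$ and independent of $\prec$.

\begin{definition}\label{record}
An index $i\geq 1$ is a \emph{record for $x$} if $r_i(x)<r_j(x)$ for all $j\geq 1$ with $j\prec i$. We write $R(x)$ for the number of records for $x$.
\end{definition}

\begin{lemma}\label{records}
For every $x\in X$ we have $\E R(x)\leq m$. Moreover, if $1\leq l\leq k$ and $B$ is an event with $\PP(B)\leq 1/l$, then
$$
\E\big[\Lambda^{R(x)}1_B\big]\leq e^2/l.
$$
\end{lemma}

\begin{proof}
Break ties among the numbers $r_i(x)$ in a fixed way; this can only create more records. The events `the $j$th index in the order is a record' are then independent, with probabilities $1/j$. Hence $\E R(x)\leq\sum_{j\leq k}1/j\leq m$. Since $\Lambda^m\leq 2$, we also have
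$$
\E\Lambda^{mR(x)}\leq\prod_{j=1}^k(1+1/j)=k+1\leq e^m.
$$
By H\"older's inequality, $\E[\Lambda^{R(x)}1_B]\leq e\,l^{-1+1/m}\leq e^2/l$.
\end{proof}

\begin{definition}\label{clusters}
For $t\in\Z$, let $a_t(x)$ be the $\prec$-first index $i\in\{0,\dots,k\}$ with $r_i(x)\leq\beta2^t$. Two points $x,y$ are in the same \emph{$t$-cluster} if $a_s(x)=a_s(y)$ for all $s\geq t$. Set
$$
\rho(x,y):=\max\{2^t\mid a_t(x)\neq a_t(y)\},
$$
with $\rho(x,y)=0$ if there is no such $t$, and set
$$
J_t(x):=|\{s\geq t\mid a_s(x)\neq a_{s+1}(x)\}|.
$$
\end{definition}

If $2^t\geq\diam X$, then $a_t$ is identically zero. As $t$ decreases, $a_t(x)$ can only move later in the order, and each new value it takes is a record for $x$. Therefore
\begin{equation}\label{jr}
J_t(x)\leq R(x).
\end{equation}
Both $a_t$ and $J_t$ are constant on $t$-clusters.

\begin{lemma}\label{frt}
For all $x,y\in X$ we have $\E\big[\Lambda^{R(x)}\rho(x,y)\big]\lesssim m\,d(x,y)$.
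\end{lemma}

\begin{proof}
Let $r_i^-$ and $r_i^+$ be the smaller and the larger of $r_i(x)$ and $r_i(y)$, so that $r_i^+-r_i^-\leq d(x,y)$. Relabel so that $r_1^-\leq\cdots\leq r_k^-$. For $i\geq1$, let $B_i$ be the event that $i$ precedes $1,\dots,i-1$, which has probability $1/i$. Let $B_0$ be the sure event.

Suppose that $a_t(x)\neq a_t(y)$, and let $i$ be the earlier of these two indices. Then $r_i^-\leq\beta2^t<r_i^+$. Also $i$ is the first index $j$ with $r_j^-\leq\beta 2^t$, so $B_i$ occurs. Thus
$$
\rho(x,y)\leq\sum_{i=0}^k1_{B_i}\sum_{t\in\Z}2^t\,1_{\{r_i^-\leq\beta2^t<r_i^+\}}.
$$
As $\beta2^t$ is uniform on $[2^t,2^{t+1})$, the inner sum has expectation $r_i^+-r_i^-$. It is independent of $\prec$, so Lemma \ref{records} gives
$$
\E\big[\Lambda^{R(x)}\rho(x,y)\big]\leq e^2\Big(1+\sum_{i=1}^k\frac1i\Big)d(x,y)\leq 2e^2m\,d(x,y),
$$
as required.
\end{proof}

\section{Euclidean embeddings of unions}\label{eucsec}

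We now prove Theorem \ref{extension}, and then the finite case of Theorem \ref{hilbert}. Keep the notation of Section \ref{partsec}, and assume that for each $i\geq 1$ we are given an isometric embedding $\iota_i$ of $U_i$ into a Hilbert space.

\subsubsection*{Extending Lipschitz maps}

The following consequence of Kirszbraun's theorem removes an additive error.

\begin{lemma}\label{kirsz}
Let $g$ and $h$ be maps from a finite set $Q$ to Hilbert spaces, and suppose that
$$
\|h(x)-h(y)\|\leq L\big(\|g(x)-g(y)\|+\delta\big)\qquad(x,y\in Q).
$$
Then there is a map $h'$, with the same domain and target as $h$, such that for all $x,y\in Q$,
$$
\|h'(x)-h'(y)\|\leq\Lambda L\|g(x)-g(y)\|\quad\text{and}\quad\|h'(x)-h(x)\|\leq L\sqrt m\,\delta.
$$
\end{lemma}

\begin{proof}
Let $(e_x)_{x\in Q}$ be an orthonormal family, and put $\hat x:=(\Lambda g(x),\sqrt m\,\delta e_x)$. Since
$$
(s+\delta)^2\leq(1+1/m)s^2+(1+m)\delta^2\leq\Lambda^2s^2+2m\delta^2,
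$$
the map $\hat x\mapsto h(x)$ is $L$-Lipschitz. Extend it by Kirszbraun's theorem, and let $h'(x)$ be the value of the extension at $(\Lambda g(x),0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extension}]
Take $U_0=S$ and $g_0=f\circ\pi$. For $i\geq1$, let $g_i$ be a nearest point map $X\to U_i$ followed by $\iota_i$. The triangle inequality gives
\begin{align}
\|g_i(x)-g_i(y)\|&\leq d(x,y)+r_i(x)+r_i(y)\qquad(i\geq0),\label{gup}\\
\|g_i(x)-g_i(y)\|&\geq d(x,y)-r_i(x)-r_i(y)\qquad(i\geq1).\label{glow}
\end{align}
Choose integers $t_-<t_+$ such that $2^{t_+}\geq\diam X$ and all non-zero distances in $X$ exceed $2^{t_-+1}$.

Fix $\prec$ and $\beta$ for now. By downward induction on $t\in[t_-,t_+]$, we construct maps $F_t:X\to\HH$ with the following properties.
\begin{enumerate}[(a)]
\item If $x,y$ lie in the same $t$-cluster and $a=a_t(x)$, then
$$
\|F_t(x)-F_t(y)\|\leq\Lambda^{J_t(x)}\|g_a(x)-g_a(y)\|.
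$$
\item If $t<t_+$, then $\|F_t(x)-F_{t+1}(x)\|\leq 12\sqrt m\,\Lambda^{R(x)}2^t$. The left side is zero when $a_t(x)=a_{t+1}(x)$.
\end{enumerate}
Start with $F_{t_+}=g_0$. Given $F_{t+1}$, consider a $t$-cluster $Q$, on which $a_t=a$ and $a_{t+1}=b$, say. If $a=b$, put $F_t=F_{t+1}$ on $Q$. Otherwise $b\prec a$, so $a\geq1$. On $Q$ we have $r_a\leq2^{t+1}$ and $r_b\leq2^{t+2}$, so lines \eqref{gup} and \eqref{glow} give
$$
\|g_b(x)-g_b(y)\|\leq\|g_a(x)-g_a(y)\|+12\cdot2^t\qquad(x,y\in Q).
$$
As $Q$ lies in one $(t+1)$-cluster, we may apply Lemma \ref{kirsz} on $Q$ with $h=F_{t+1}$, $g=g_a$, $L=\Lambda^{J_{t+1}}$ and $\delta=12\cdot2^t$. Let $F_t$ be the resulting map on $Q$. Then (a) holds because $J_t=J_{t+1}+1$ on $Q$, and (b) holds by line \eqref{jr}.

Write $\widetilde F=F_{t_-}$. If $a_t(x)\neq a_{t+1}(x)$, then $a_t(x)\neq0$, and so $2^t<r_0(x)$. Summing (b) therefore gives
\begin{equation}\label{close}
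\|\widetilde F(x)-g_0(x)\|\lesssim\sqrt m\,\Lambda^{R(x)}r_0(x).
\end{equation}
We also claim that
\begin{equation}\label{randlip}
\|\widetilde F(x)-\widetilde F(y)\|\lesssim\big(\Lambda^{R(x)}+\Lambda^{R(y)}\big)\big(d(x,y)+\sqrt m\,\rho(x,y)\big).
\end{equation}
If $\rho(x,y)=0$, then $x$ and $y$ share a $t_-$-cluster, and both belong to $U_a$ for $a=a_{t_-}(x)$. The claim then follows from (a) and line \eqref{gup}. If $\rho(x,y)=2^t$, then $t_-\leq t<t_+$, and $x$ and $y$ share a $(t+1)$-cluster. Hence
$$
\|F_{t+1}(x)-F_{t+1}(y)\|\leq\Lambda^{R(x)}\big(d(x,y)+2^{t+3}\big).
$$
By (b), $\|\widetilde F(z)-F_{t+1}(z)\|\lesssim\sqrt m\,\Lambda^{R(z)}2^t$ for every $z$, and the claim follows again.

Only finitely many families $(a_t)$ occur as $\prec$ and $\beta$ vary, and we may take $\widetilde F$ to depend only on this family. Define $F:=\E\widetilde F$. Taking expectations in lines \eqref{close} and \eqref{randlip}, and using Lemmas \ref{records} and \ref{frt}, gives the two assertions of the theorem.
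\end{proof}

\begin{corollary}\label{gi}
There is a universal constant $C_1\geq1$ such that for each $i\geq 1$ there is a map $G_i$ from $X$ to Hilbert space with
$$
d(x,y)-C_1\sqrt m\,r_i(x)\leq\|G_i(x)-G_i(y)\|\lesssim m^{3/2}d(x,y)\qquad(x,y\in X).
$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{extension} to $\iota_i$. By line \eqref{glow}, the extension $F$ satisfies
$$
\|F(x)-F(y)\|\geq d(x,y)-C_0\sqrt m\,\big(r_i(x)+r_i(y)\big)
$$
for a universal $C_0\geq1$. Put $G_i:=\sqrt2\,(F,C_0\sqrt m\,r_i)$. The upper bound is clear, and
\begin{align*}
\|G_i(x)-G_i(y)\|&\geq\|F(x)-F(y)\|+C_0\sqrt m\,|r_i(x)-r_i(y)|\\
&\geq d(x,y)-2C_0\sqrt m\,r_i(x).\qedhere
\end{align*}
\end{proof}

\subsubsection*{Patching kernels}

The next lemma applies formula \eqref{patch} to Gaussian kernels at all dyadic scales.

\begin{lemma}\label{cone}
For every Hilbert space $\HH$ there is a map $\Psi$ from $\HH\times[0,\infty)$ to a Hilbert space such that $\Psi(g,0)=0$ and
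$$
\min\{\|g-g'\|,w\}\lesssim\|\Psi(g,w)-\Psi(g',w')\|\lesssim\|g-g'\|+|w-w'|.
$$
\end{lemma}

\begin{proof}
By Schoenberg's theorem, for each $t\in\Z$ there are unit vectors $S_t(g)$ with $\langle S_t(g),S_t(g')\rangle=\exp(-4^{-t}\|g-g'\|^2)$. Let $\phi_t(w)$ equal $\cos(\frac\pi2(\log_2w-t))$ on $[2^{t-1},2^{t+1}]$ and zero elsewhere, so that $\sum_t\phi_t(w)^2=1$ for $w>0$. Define
$$
\Psi(g,w):=\bigoplus_{t\in\Z}w\,\phi_t(w)S_t(g).
$$
The functions $w\phi_t(w)$ are uniformly Lipschitz, and at most two are non-zero at any point. Hence $\Psi$ is Lipschitz in $w$, with a universal constant. Since $2^t\asymp w$ whenever $\phi_t(w)\neq0$, we also have
$$
\|\Psi(g,w)-\Psi(g',w)\|^2=2w^2\sum_t\phi_t(w)^2\big(1-e^{-4^{-t}\|g-g'\|^2}\big)\asymp\min\{\|g-g'\|,w\}^2.
$$
These two facts give the upper bound, and also
$$
\min\{\|g-g'\|,w\}\lesssim\|\Psi(g,w)-\Psi(g',w')\|+|w-w'|.
$$
The last term is at most the one before it, because $\|\Psi(g,w)\|=w$.
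\end{proof}

\begin{proposition}\label{finite}
Under the assumptions of this section, $c_2(X)\lesssim m^2$.
\end{proposition}

\begin{proof}
Here all indices range over $\{1,\dots,k\}$. Define
$$
b_i(x):=\min\big(\{\diam X\}\cup\{r_j(x)\mid j\prec i\}\big),\qquad w_i(x):=\max\{b_i(x)-r_i(x),0\}.
$$
Each $w_i$ is $2$-Lipschitz, and $w_i(x)=0$ unless $i$ is a record for $x$. With $G_i$ as in Corollary \ref{gi}, set
$$
\Phi(x):=\bigoplus_{i=1}^k\Psi\big(G_i(x),m^{3/2}w_i(x)\big).
$$
We regard $\Phi(x)$ as a square-integrable function of the random order, so that $\Phi$ takes values in a Hilbert space.

Fix $x\neq y$ and write $d=d(x,y)$. For each order, $\Phi(x)-\Phi(y)$ has at most $R(x)+R(y)$ non-zero summands, each of norm $\lesssim m^{3/2}d$. Lemma \ref{records} gives $\|\Phi(x)-\Phi(y)\|^2\lesssim m^4d^2$.

For the lower bound, put $s=d/(2C_1\sqrt m)$, and let $j$ be the first index with $r_j(x)\leq s$. The numbers $w_i(x)$ are the successive drops of a running minimum that ends at zero, so
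$$
\sum_{i\succeq j}w_i(x)=b_j(x)>s.
$$
Every non-zero term in this sum comes from a record $i$ with $r_i(x)\leq s$. With probability at least $1/2$ we have $R(x)\leq2m$, and then one such $i$ has $w_i(x)\geq s/(2m)$. For this $i$,
$$
\|G_i(x)-G_i(y)\|\geq d/2\quad\text{and}\quad m^{3/2}w_i(x)\geq d/(4C_1).
$$
Lemma \ref{cone} now gives $\|\Phi(x)-\Phi(y)\|\gtrsim d$.
\end{proof}

\section{Some probabilistic convex geometry}\label{smallsec}

This section treats $1\leq p<2$. We embed Euclidean space into $\ell^p$ in two independent random ways, round each copy to a grid, and join the two copies. A Lipschitz map on the union then has a gradient that is adapted to both grids, and this forces the gradient to be small.

Almost Euclidean subspaces of $\ell^1$ were used to obstruct Lipschitz extension by Johnson and Lindenstrauss \cite{JL}, and smoothing a map defined on a net goes back to Bourgain \cite{Bo87}. Lemma \ref{matrices} is a form of the theorems of Figiel, Lindenstrauss and Milman \cite{FLM} and Kashin \cite{Ka}.\footnote{We also recall rounded Gaussian coordinates being used in a similar way, with many coordinate systems rather than two, in a recent OpenAI preprint on integrality gaps for uniform sparsest cut. We have not checked this recollection against that text. We use no result from it, and claim no novelty for the rounding device.}

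\begin{definition}\label{numbers}
For a large integer $n$, define the following numbers.
\begin{enumerate}[(a)]
\item If $p=1$, then $\tau=n^{-1/2}$ and $\epsilon=n^{-3/2}$.
\item If $p>1$, then $\tau=n^{-\frac14(\frac1p-\frac12)}$ and $\epsilon=\tau^2$.
\item In both cases, $M=\lceil n/\epsilon^3\rceil$ and $K=\lceil6\sqrt n/\epsilon\rceil$.
\end{enumerate}
\end{definition}

\noindent Note that $\epsilon\leq\tau\leq1$ and $M\leq n^6$. Moreover,
\begin{equation}\label{mtau}
M^{1-1/p}\lesssim\sqrt n\,\tau.
\end{equation}
This is clear if $p=1$. If $p>1$, the left side is $\lesssim n^{1-1/p}\epsilon^{-3/2}=\sqrt n\,\tau$.

\begin{proposition}\label{small}
For all large $n$ there is a $(p,2)$-union $X$ with $\log|X|\lesssim n\log n$ and $c_p(X)\gtrsim1/(\tau\sqrt{\log n})$.
\end{proposition}

Write $|\cdot|$ for Euclidean norms and $|\cdot|_1$ for $\ell^1$ norms. Let $\mu_p$ be the $p$th absolute moment of a standard Gaussian, and put
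$$
\|y\|_*:=\Big(\frac1{M\mu_p}\sum_{j=1}^M|y_j|^p\Big)^{1/p}\qquad(y\in\R^M).
$$

\begin{lemma}\label{matrices}
For large $n$ there are $M\times n$ matrices $G_1,G_2$, with rows $g_{s,j}$, that have the following properties.
\begin{enumerate}[(i)]
\item $\big|\|G_sx\|_*-|x|\big|\leq\epsilon|x|$ for $x\in\R^n$ and $s=1,2$.
\item $\sqrt n/2\leq|g_{s,j}|\leq2\sqrt n$, and no two rows are parallel.
\item For all $\varphi_1,\varphi_2\in\R^M$,
$$
|G_1^T\varphi_1|\lesssim|G_1^T\varphi_1-G_2^T\varphi_2|+\sqrt{\log n}\,\big(|\varphi_1|_1+|\varphi_2|_1\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Take all entries to be independent standard Gaussians. For a fixed unit vector $x$, Bernstein's inequality shows that $|\|G_sx\|_*-1|>\epsilon/4$ with probability at most $2e^{-c\epsilon^2M}\leq2e^{-cn/\epsilon}$. The unit sphere has an $\epsilon/4$-net with at most $(12/\epsilon)^n$ points. The usual net argument then gives (i) with probability tending to one.

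Define $\Gamma:\R^{2M}\to\R^n$ by $\Gamma(\varphi_1,\varphi_2)=n^{-1/2}(G_1^T\varphi_1-G_2^T\varphi_2)$. Let $b=\lfloor c'n/\log n\rfloor$ for a small constant $c'>0$. The restricted isometry property of Gaussian matrices \cite{BDDW} says that, with probability tending to one,
$$
|\psi|/2\leq|\Gamma\psi|\leq2|\psi|
$$
for all $\psi$ with at most $b$ non-zero entries. This implies (ii).

Split any $\psi\in\R^{2M}$ as $\psi^1+\psi^2+\cdots$, where $\psi^1$ holds the $b$ entries of largest modulus, $\psi^2$ the next $b$, and so on. Then $|\psi^{l+1}|\leq|\psi^l|_1/\sqrt b$, so $\sum_{l\geq2}|\psi^l|\leq|\psi|_1/\sqrt b$. It follows that
$$
|\Gamma\psi|\leq2|\psi|+2|\psi|_1/\sqrt b\qquad\text{and}\qquad|\psi|\leq2|\Gamma\psi|+5|\psi|_1/\sqrt b.
$$
Apply the first inequality to $(\varphi_1,0)$ and the second to $(\varphi_1,\varphi_2)$. Since $n/b\lesssim\log n$, this gives (iii).
\end{proof}

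The next lemma is the standard way of joining two spaces along a correspondence. The twisted unions of \cite{NR} are of this type.

\begin{lemma}\label{glue}
Let $(A_1,d_1)$ and $(A_2,d_2)$ be finite metric spaces, let $r>0$, and let $\mathcal C\subseteq A_1\times A_2$ be non-empty. Suppose that $|d_1(a,a')-d_2(b,b')|\leq2r$ for all $(a,b),(a',b')\in\mathcal C$. Then there is a metric $d$ on $A_1\sqcup A_2$ that extends $d_1$ and $d_2$, with $d(a,b)=r$ for all $(a,b)\in\mathcal C$.
\end{lemma}

\begin{proof}
For $x\in A_1$ and $y\in A_2$, set
$$
d(x,y):=\min_{(a,b)\in\mathcal C}\big(d_1(x,a)+r+d_2(b,y)\big).
$$
Up to symmetry, the only triangle inequality that is not immediate is $d_1(x,x')\leq d(x,y)+d(x',y)$. It follows from $d_1(a,a')\leq2r+d_2(b,y)+d_2(y,b')$.
\end{proof}

Define $q_s:\R^n\to\R^M$ by
$$
q_s(x)_j:=\epsilon\max\big\{-K,\min\{K,\lfloor\langle g_{s,j},x\rangle/\epsilon\rfloor\}\big\},
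$$
and let $A_s=q_s(\R^n)$, with the metric from $\|\cdot\|_*$. The map $q_s$ is constant on each face of an arrangement of $2KM$ hyperplanes in $\R^n$, so $|A_s|\leq(4KM+1)^n$. There is no truncation when $|x|\leq3$, so part (i) of Lemma \ref{matrices} gives
\begin{equation}\label{chart}
\big|\,\|q_s(x)-q_s(y)\|_*-|x-y|\,\big|\leq8\epsilon\qquad(|x|,|y|\leq3).
\end{equation}
Let $X=A_1\sqcup A_2$ be given by Lemma \ref{glue}, with $r=8\epsilon$ and $\mathcal C=\{(q_1(x),q_2(x))\mid|x|\leq3\}$. Then $X$ is a $(p,2)$-union, $\log|X|\lesssim n\log n$, and $\diam X\lesssim\sqrt n$.

Fix a $1$-Lipschitz map $\Phi:X\to L^p(\Omega)$. Let $\gamma$ be a centred Gaussian vector in $\R^n$ with covariance $I/n$, and put
$$
f_s:=\Phi\circ q_s,\qquad h_s(x):=\E f_s(x+\tau\gamma).
$$
We regard these as scalar functions on $\R^n\times\Omega$. Thus $\nabla h_s(x)$ belongs to $L^p(\Omega;\R^n)$, where $\R^n$ has its Euclidean norm. All $L^p$ norms over $\Omega$ are written $\|\cdot\|$.

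Let $|x|=1$. The event $|x+\tau\gamma|>3$ has probability at most $e^{-n/2}$. Combining this with line \eqref{chart} and the bound on $\diam X$, we get
\begin{equation}\label{smooth}
\|h_1(x)-f_1(x)\|\lesssim\tau,\qquad\big(\E\|(f_1-f_2)(x+\tau\gamma)\|^2\big)^{1/2}\lesssim\epsilon.
\end{equation}

\begin{lemma}\label{gradient}
If $|x|=1$, then $\|\nabla h_1(x)\|\lesssim\tau\sqrt{n\log n}$.
\end{lemma}

\begin{proof}
The function $f_s$ is piecewise constant, with jumps along the hyperplanes $H_{j,l}=\{z\mid\langle g_{s,j},z\rangle=l\epsilon\}$. These are distinct, by part (ii) of Lemma \ref{matrices}. So at almost every $z\in H_{j,l}$ only the $j$th coordinate of $q_s$ jumps, and by at most $\epsilon$. The jump $J(z)\in L^p(\Omega)$ of $f_s$ therefore has $\|J(z)\|\lesssim\epsilon M^{-1/p}$.

Convolving the distributional gradient of $f_s$ with the density $\nu$ of $\tau\gamma$ gives $\nabla h_s(x)=G_s^T\varphi_s$, where
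$$
\varphi_{s,j}=\frac1{|g_{s,j}|}\sum_l\int_{H_{j,l}}J(z)\,\nu(z-x)\,dz
$$
and $dz$ is surface measure. The numbers $\int_{H_{j,l}}\nu(z-x)\,dz$ are the values of a one-dimensional Gaussian density of variance $\tau^2/n$ along a progression of step $\epsilon/|g_{s,j}|$. Their sum over $l$ is at most $|g_{s,j}|/\epsilon+\sqrt n/\tau\lesssim|g_{s,j}|/\epsilon$. Hence $\|\varphi_{s,j}\|\lesssim M^{-1/p}$, and line \eqref{mtau} gives
\begin{equation}\label{coeff}
\sum_{s,j}\|\varphi_{s,j}\|\lesssim\sqrt n\,\tau.
\end{equation}

Next, write $e=(f_1-f_2)(x+\tau\gamma)$, so that $\nabla(h_1-h_2)(x)=\frac n\tau\E[\gamma e]$. If $p=1$, then line \eqref{smooth} and the Cauchy--Schwarz inequality give $\|\E[\gamma e]\|\lesssim\epsilon$. If $p>1$, then H\"older's inequality gives, pointwise on $\Omega$,
$$
|\E[\gamma e]|=\sup_{|v|=1}\E[\langle\gamma,v\rangle e]\lesssim n^{-1/2}(\E|e|^p)^{1/p},
$$
and so $\|\E[\gamma e]\|\lesssim n^{-1/2}\epsilon$. In both cases, Definition \ref{numbers} yields
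\begin{equation}\label{agree}
\|G_1^T\varphi_1-G_2^T\varphi_2\|\lesssim\sqrt n\,\tau.
\end{equation}
Now apply part (iii) of Lemma \ref{matrices} at each point of $\Omega$, take $L^p$ norms, and use lines \eqref{coeff} and \eqref{agree}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
Let $(x,y)$ be a uniformly random orthonormal pair in $\R^n$, and put $z(\theta)=x\cos\theta+y\sin\theta$. Given $z(\theta)$, the vector $z'(\theta)$ is uniform on the unit sphere of $z(\theta)^\perp$. As $p\leq2$, this implies that
$$
\E\big\|\langle\nabla h_1(z(\theta)),z'(\theta)\rangle\big\|^p\leq(n-1)^{-p/2}\,\E\|\nabla h_1(z(\theta))\|^p.
$$
Integrating over $[0,\pi/2]$ and using Lemma \ref{gradient} gives $\E\|h_1(x)-h_1(y)\|\lesssim\tau\sqrt{\log n}$. By line \eqref{smooth}, some orthonormal pair then satisfies
$$
\|\Phi(q_1(x))-\Phi(q_1(y))\|\lesssim\tau\sqrt{\log n}.
$$
On the other hand, $d(q_1(x),q_1(y))\geq\sqrt2-8\epsilon\geq1$ by line \eqref{chart}.
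\end{proof}

\section{Some analysis on tori}\label{largesec}

This section treats $2<p<\infty$, by an explicit construction. Smoothing on a torus and then applying Rosenthal's inequality is the method behind the metric $X_p$ inequalities of Naor and Schechtman \cite{NS}.

\begin{proposition}\label{large}
Let $n\geq2$, and put $\lambda=n^{-\frac{p-2}{p(p+4)}}$. There is a $(p,2)$-union $X$ with $2(2n)^{2n}$ points and $c_p(X)\gtrsim\lambda^{\frac1p-\frac12}$.
\end{proposition}

Let $\T=\R/2\pi\Z$, and for $u\in\T^n$ write $|u|_q=(\sum_j|e^{iu_j}-1|^q)^{1/q}$. For $z=(u,v)\in\T^n\times\T^n$, define
$$
N_1(z):=\big(|u|_p^p+\lambda^p|u-v|_2^p\big)^{1/p},\qquad N_2(z):=\big(|v|_p^p+\lambda^p|u-v|_2^p\big)^{1/p}.
$$
Each metric $d_s(z,z')=N_s(z-z')$ is induced from an $\ell^p$-sum of Euclidean spaces, so it embeds isometrically into $L^p$. Changing one coordinate of $v$ is cheap for $d_1$, and changing one coordinate of $u$ is cheap for $d_2$. Nevertheless, the two metrics are close at large scales.

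\begin{lemma}\label{defect}
For all $z$, we have $|N_1(z)-N_2(z)|\leq2^p\lambda n^{1/p}$.
\end{lemma}

\begin{proof}
Put $c=\lambda|u-v|_2$. Both $N_1(z)$ and $N_2(z)$ lie between $c$ and $(c^p+2^pn)^{1/p}$. If $c\geq n^{1/p}/\lambda$, they therefore differ by at most
$$
2^pn\,c^{1-p}\leq2^p\lambda^{p-1}n^{1/p}\leq 2^p\lambda n^{1/p}.
$$
If $c\leq n^{1/p}/\lambda$, they differ by at most
$$
|u-v|_p\leq2|u-v|_2^{2/p}\leq2n^{2/p^2}\lambda^{-4/p}=2\lambda n^{1/p},
$$
where the last equality is the definition of $\lambda$.
\end{proof}

Let $A_s$ be the subgroup $(\frac\pi n\Z/2\pi\Z)^{2n}$ of $\T^{2n}$, with the metric $d_s$. Let $X=A_1\sqcup A_2$ be given by Lemma \ref{glue}, where $\mathcal C$ is the diagonal and $r=2^p\lambda n^{1/p}$.

Fix a $1$-Lipschitz map $\Phi:X\to L^p(\Omega)$. For $z\in\T^{2n}$, let $f_s(z)$ be the value of $\Phi$ at the point of $A_s$ obtained by rounding each coordinate of $z$ down. In this section $\|\cdot\|$ is the norm of $L^p(\T^{2n}\times\Omega)$, where the torus has its Haar probability measure. Thus
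\begin{equation}\label{f12}
\|f_1-f_2\|\lesssim\lambda n^{1/p}.
\end{equation}
Let $\sigma=\sqrt\lambda$, and let $\gamma$ now be a standard Gaussian vector in $\R^n$. Define operators on $L^p(\T^{2n}\times\Omega)$ by
$$
S_wf(u,v):=f(u+w,v+w),\qquad P:=\E S_{\sigma\gamma},\qquad T_j:=\sigma^{-1}\E[\gamma_jS_{\sigma\gamma}],
$$
where $w\in\R^n$. Then $T_jf$ is the derivative of $S_wPf$ with respect to $w_j$ at $w=0$.

Rounding moves a point by $\lesssim1$ in the metric $d_1$, and $\sigma n^{1/p}\geq1$. Since the translations $S_w$ leave $u-v$ unchanged, it follows that
\begin{equation}\label{shift}
\|Pf_1-f_1\|\leq\big(\E\|S_{\sigma\gamma}f_1-f_1\|^p\big)^{1/p}\lesssim\sigma n^{1/p}.
\end{equation}

\begin{lemma}\label{derivs}
We have
$$
\Big\|\Big(\sum_j|T_jf_1|^2\Big)^{1/2}\Big\|\lesssim n^{1/p}\qquad\text{and}\qquad\Big(\sum_j\|T_jf_1\|^p\Big)^{1/p}\lesssim\sigma n^{1/p}.
$$
\end{lemma}

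\begin{proof}
The $\gamma_j$ are orthonormal and have mean zero, so Bessel's inequality gives $\sum_j|T_jf|^2\leq\sigma^{-2}\E|S_{\sigma\gamma}f-f|^2$ pointwise, for any $f$. As $p\geq2$, we obtain
\begin{equation}\label{bessel}
\Big(\sum_j\|T_jf\|^p\Big)^{1/p}\leq\Big\|\Big(\sum_j|T_jf|^2\Big)^{1/2}\Big\|\leq\frac{(\E\|S_{\sigma\gamma}f-f\|^p)^{1/p}}\sigma\leq\frac{2\|f\|}\sigma.
\end{equation}
Together with line \eqref{shift}, this proves the first assertion.

Let $E_j^u$ and $E_j^v$ be the operators that average over the coordinates $u_j$ and $v_j$ respectively. They are contractions that commute with $T_j$, and $T_jE_j^vE_j^u=0$. The definitions of $d_1$ and $d_2$ give
$$
\|f_1-E_j^vf_1\|\leq2\lambda\qquad\text{and}\qquad\|f_2-E_j^uf_2\|\leq2\lambda.
$$
Apply $T_j$, which has norm at most $1/\sigma$, to the identity
$$
f_1=(f_1-E_j^vf_1)+E_j^v(f_1-f_2)+E_j^v(f_2-E_j^uf_2)+E_j^vE_j^uf_2.
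$$
The result is that $\|T_jf_1\|\leq4\lambda/\sigma+\|T_j(f_1-f_2)\|$. Now take the $\ell^p$ norm over $j$, and use line \eqref{bessel} for $f=f_1-f_2$ together with line \eqref{f12}. Since $\lambda/\sigma=\sigma$, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{large}]
Let $\xi\in\{-1,0,1\}^n$ have independent symmetric coordinates, each non-zero with probability $\lambda$. We have
$$
S_{\pi\xi}Pf_1-Pf_1=\int_0^\pi S_{t\xi}\Big(\sum_j\xi_jT_jf_1\Big)dt,
$$
and each $S_{t\xi}$ is an isometry. Applying Rosenthal's inequality pointwise, and then Lemma \ref{derivs}, gives
\begin{align*}
\E\|S_{\pi\xi}Pf_1-Pf_1\|^p&\lesssim\lambda\sum_j\|T_jf_1\|^p+\lambda^{p/2}\Big\|\Big(\sum_j|T_jf_1|^2\Big)^{1/2}\Big\|^p\\
&\lesssim\lambda^{p/2}n.
\end{align*}
By line \eqref{shift}, we also have $\E\|S_{\pi\xi}f_1-f_1\|^p\lesssim\lambda^{p/2}n$.

On the other hand, translation by $(\pi\xi,\pi\xi)$ preserves the grid and commutes with rounding, and $\E N_1(\pi\xi,\pi\xi)^p=2^p\lambda n$. If $\Phi$ contracts no distance by a factor of more than $D$, it follows that $\lambda n/D^p\lesssim\lambda^{p/2}n$. Hence $D\gtrsim\lambda^{1/p-1/2}$.
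\end{proof}

\section{Main results}\label{mainsec}

It remains to collect the results of the last three sections.

\begin{proof}[Proof of Theorem \ref{hilbert}]
Every finite subset of a $(2,k)$-union is again a $(2,k)$-union, whose pieces may be taken non-empty. By Proposition \ref{finite}, all finite subsets of $X$ embed into Hilbert space with distortion at most $C(\log k)^2$. Normalise these embeddings to vanish at a common base point. Their ultraproduct, along an ultrafilter containing the tails of the directed set of finite subsets, embeds $X$ with the same distortion. Its target is an ultraproduct of Hilbert spaces, and so a Hilbert space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}]
For all large $n$, Proposition \ref{small} or Proposition \ref{large} provides a $(p,2)$-union with at most $\exp(Cn\log n)$ points, whose $L^p$ distortion is at least a fixed positive power of $n$. Given $N$, take the largest $n$ with $\exp(Cn\log n)\leq N$. Then $n\asymp\log N/\log\log N$, which gives the first assertion. When $p=1$, Proposition \ref{small} gives
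$$
c_1(X)\gtrsim\sqrt{\frac n{\log n}}\asymp\frac{\sqrt{\log N}}{\log\log N},
$$
which is the second.
\end{proof}

Two comments on the sharpness of these results are in order.

\begin{remark}\label{sharp}
Let $(X,d)$ be a $(1,2)$-union with $N$ points. The square root of an $L^1$ metric is Hilbertian \cite{Sch}, so $(X,\sqrt d)$ is a $(2,2)$-union, and embeds into Hilbert space with bounded distortion by \cite{MM}. In particular, $(X,d)$ has a quasisymmetric embedding into Hilbert space with a universal modulus. Chang, Naor and Ren \cite{CNR} prove that an $N$-point space with such an embedding has Euclidean distortion $O(\sqrt{\log N})$. Hence
$$
c_1(X)\leq c_2(X)\lesssim\sqrt{\log N},
$$
and only the factor $\log\log N$ in Theorem \ref{lp} is in question. We have not tried to optimise the exponent $c(p)$ for $p>1$.
\end{remark}

\begin{remark}\label{open}
Theorem \ref{hilbert} and \cite{LLR} give $\log k\lesssim D_k\lesssim(\log k)^2$, and we do not know the correct exponent. Our bound is a product of three losses: $\log k$ from Lemma \ref{frt}, $\sqrt{\log k}$ from Lemma \ref{kirsz}, and $\sqrt{\log k}$ from the number of active summands in Proposition \ref{finite}. The proof uses that the pieces are \emph{isometrically} Euclidean, since any distortion of the pieces would be incurred again at each record. We make no polylogarithmic claim for pieces that are only bi-Lipschitz to Euclidean sets.
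\end{remark}

\end{document}
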